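# Recovering finite spectra from spaces, and ghosts over the spherical Witt vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freyd's generating hypothesis predicts that homotopy groups detect maps between finite spectra, and that they determine finite spectra. We prove both statements with the homotopy groups replaced by the underlying space, the second one $p$-adically. Every map of *spaces* $\Omega^\infty X\to\Omega^\infty Y$ functorially induces a map of spectra $X_p\to Y_p$, with no connectivity hypothesis. In the other direction, we show that the generating hypothesis is false over the spherical Witt vectors of every perfect field that is not algebraic over $\mathbb F_p$. We also construct $E_\infty$-rings that agree with the $p$-complete sphere in any given range and satisfy the hypothesis. This construction proves a conjecture of Shepperson and Strickland.

## 1. Introduction

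A *ghost* is a map inducing zero on homotopy groups. Freyd [F] conjectured that every ghost between finite spectra is zero. He showed that this *generating hypothesis* (GH) would make the module $\pi_*X$ a complete invariant of a finite spectrum $X$.

### Previous results

To gain insight into GH, Chebolu, Christensen and Mináč [CCM] studied ghosts in stable module categories. Many analogues of GH have now been settled:

- for finite groups [BCCM, CaCM] and for rings [Lo, HLP];
- in the $K(h)$-local category, where it fails (Barthel [Ba]);
- for $BP_*BP$-comodules and cellular $\mathbb C$-motivic spectra (Ma–Xu [MX]), and for $G$-spectra with $G$ finite and nontrivial (Ma–Shi–Xu–Zhang [MSXZ]). In these cases there are arbitrarily long nonzero composites of ghosts.

Much less is known about finite spectra themselves. Devinatz [D] proved that, at odd primes, a ghost from a finite spectrum to the sphere vanishes $K$-locally.

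Bousfield and Kuhn [Bo, K] proved that the space $\Omega^\infty X$ functorially determines each telescopic localization $L_{T(h)}X$ with $h\ge1$. This does not recover $X$. Even to detect maps in this way, one needs these localizations to be jointly faithful, as the chromatic splitting conjecture predicts [H1].

Shepperson and Strickland [SS] constructed graded rings having some of the properties that GH predicts for the stable stems.

### New results

Fix a prime $p$, and write $X_p$ for the $p$-completion of $X$.

**Theorem A.** *Let $X,Y$ range over the spectra whose mod $p$ reduction is a finite spectrum. There are functions*
$$\Phi:[\Omega^\infty X,\Omega^\infty Y]\longrightarrow[X_p,Y_p],$$
*defined on all pointed homotopy classes of maps of spaces, such that $\Phi(g'g)=\Phi(g')\Phi(g)$ and $\Phi(\Omega^\infty f)=f_p$.*

**Corollary.** *Let $X,Y$ be finite spectra and let $j\geq0$.*

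1. *If $f:X\to Y$ and $\Omega^j\Omega^\infty f$ is null as a map of spaces, then $f=0$.*
2. *If the spaces $\Omega^j\Omega^\infty X$ and $\Omega^j\Omega^\infty Y$ are homotopy equivalent, then $X_p\simeq Y_p$ for every $p$.*
3. *If the first space is a pointed homotopy retract of the second, then $X_p$ is a retract of $Y_p$ for every $p$.*

The corollary follows by applying Theorem A to $\Sigma^{-j}X$ and $\Sigma^{-j}Y$. For (1), use that the finitely generated group $[X,Y]$ embeds in $\prod_p[X_p,Y_p]$.

In particular, an arbitrarily highly connected cover of the space $\Omega^\infty X$ determines all of $X_p$, including the homotopy groups that were discarded. Statement (1) is formal when $j=0$ and $X$ is a suspension spectrum. The point is that it survives any amount of looping. Finiteness is essential: by the Kahn–Priddy theorem, (3) fails $2$-locally for the sphere and $\Sigma^\infty\mathbb{RP}^\infty$.

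For an $E_\infty$-ring $A$, call an $A$-module *finite* if it is compact. The *ghost number* $\operatorname{gh}(A)\le\infty$ is the least $n$ such that every composite of $n$ ghosts between finite $A$-modules is zero.

For a perfect field $k$ of characteristic $p$, let $S_k$ be the spherical Witt vectors. This is the unramified extension of the $p$-complete sphere $\mathbb S_p$ with residue field $k$, and
$$\pi_*S_k=\pi_*\mathbb S_p\otimes_{\mathbb Z_p}W(k).$$
Freyd's conjecture at $p$ says that $\operatorname{gh}(S_{\mathbb F_p})=1$.

**Theorem B.** *Let $k$ be a perfect field of transcendence degree $d\le\infty$ over $\mathbb F_p$.*

1. *We have $\operatorname{gh}(S_k)\ge d+1$. If $d\geq1$, GH already fails for a two-cell $S_k$-module. If $d\ge2$, there are inequivalent finite $S_k$-modules with isomorphic homotopy modules.*
2. *If Freyd's conjecture holds at $p$, then $\operatorname{gh}(S_k)=d+1$.*

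So no proof of GH can be insensitive to unramified extension of the residue field.

Call a connective $E_\infty$-algebra over $\mathbb S_p$ *admissible* if each of its homotopy groups is finitely generated over $\mathbb Z_p$.

**Theorem C.** *Let $A_0$ be admissible and let $N\ge1$. There is an admissible augmented $A_0$-algebra $A$ such that:*

- *$\pi_nA_0\to\pi_nA$ is bijective for $n<N$ and has finite cokernel for all $n$;*
- *$A$ satisfies GH, and $\pi_*A$ is self-injective.*

*If $A_0=\mathbb S_p$, then $\operatorname{gh}(A\otimes_{\mathbb S_p}S_k)=1+\operatorname{trdeg}k$ for every perfect field $k$ of characteristic $p$.*

To my knowledge, Theorems A–C are new. **Freyd's original conjecture is neither proved nor disproved here.**

We write $\otimes$ for the smash product, $F(-,-)$ for function spectra and $D$ for the dual of a finite module. We often omit $\Sigma^\infty$.

## 2. Proof of Theorem A

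Let $\mathcal T$ be the homotopy category of finite $p$-torsion spectra, that is, the thick subcategory generated by $\mathbb S/p$.

The Segal conjecture lets us read the homology of the classifying space of an $n$-torus from cohomotopy, with a shift of $n$ degrees. This shift reaches the homotopy groups that $\Omega^\infty$ has discarded. Permuting the $n$ circles then isolates the contribution of the bottom cell.

### 2.1. Input from the Segal conjecture

For a finite group $G$, let $N_G:\Sigma^\infty BG_+\to F(BG_+,\mathbb S)$ be the norm. It is natural for isomorphisms of groups. For $G'\le G$ it satisfies $\mathrm{res}\circ N_G=N_{G'}\circ\mathrm{tr}$, where $\mathrm{tr}$ is the transfer.

We use Carlsson's theorem [C], combined with the tom Dieck splitting [LMS, Ch. V], in the following form.

> For a finite abelian $p$-group $G$, the map
> $$\bigoplus_{H\le G}\Sigma^\infty B(G/H)_+\longrightarrow F(BG_+,\mathbb S)$$
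> whose $H$-component is $N_{G/H}$ followed by inflation is a mod $p$ equivalence.

**Lemma 1.** *For such $G$ and for $Z\in\mathcal T$, the norm induces an isomorphism*
$$\pi_i(Z\otimes BG_+)\cong\operatorname{coker}\Big(\bigoplus_{C\le G,\ |C|=p}\pi_iF(B(G/C)_+,Z)\to\pi_iF(BG_+,Z)\Big).$$

*Proof.* Smashing the map above with $Z$ gives
$$\pi_iF(BG_+,Z)=\bigoplus_H\pi_i(Z\otimes B(G/H)_+).$$
By the same statement for $G/C$, the image of inflation from $G/C$ is the sum of the terms with $H\supseteq C$. Every nontrivial $H$ contains some $C$, so only the term $H=1$ remains. ∎

Let $\mathbb T$ be the circle group and $\mu_{p^m}$ its subgroup of order $p^m$, for $m\geq1$. The circle bundles $B\mu_{p^m}\to B\mathbb T$ have transfers
$$\theta_m:\Sigma B\mathbb T_+\to (B\mu_{p^m})_+.$$
By transitivity of transfers, $\mathrm{tr}\circ\theta_{m+1}=\theta_m$.

**Lemma 2.** *For $Z\in\mathcal T$ and $n\geq 1$, the maps $\theta_m^{\otimes n}$ induce an isomorphism*
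$$\pi_i\big(Z\otimes(\Sigma B\mathbb T_+)^{\otimes n}\big)\cong\lim_m\pi_i\big(Z\otimes (B\mu_{p^m}^{\,n})_+\big),$$
*where the limit is taken along transfers. It commutes with permutations of the $n$ factors.*

*Proof.* The transfer of a product of coverings is the smash product of the transfers. So the map is defined, and it commutes with permutations. We show that it is bijective for every bounded below $Z$ whose homotopy groups are finite $p$-groups.

First take $Z=H\mathbb F_p$ and $n=1$. By the Gysin sequence, each $\theta_m$ is a homology isomorphism in odd degrees. In even degrees the inclusion $\mu_{p^m}\subset\mu_{p^{m+1}}$ is a homology isomorphism. Its composite with the transfer is multiplication by $p$, so the transfer is zero in even degrees.

The homology tower is therefore the sum of the constant tower $H_*(\Sigma B\mathbb T_+;\mathbb F_p)$ and a tower with zero transition maps. By the Künneth formula, the corresponding statement holds for every $n$. This proves the case $Z=H\mathbb F_p$.

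Inverse limits of finite groups are exact, so both sides take cofiber sequences in $Z$ to long exact sequences. The claim follows for finite Postnikov systems. For fixed $i$, both sides depend only on a Postnikov truncation of $Z$, which finishes the proof. ∎

### 2.2. A functor on spaces

Let $r\geq1$, and put $n=p^r$ and $G_m=\mu_{p^m}^{\,n}$. For any pointed space $V$, define
$$M_r(V)=\lim_m\ \operatorname{coker}\Big(\bigoplus_{C\le G_m,\ |C|=p}\pi_2\operatorname{Map}(B(G_m/C),V)\to\pi_2\operatorname{Map}(BG_m,V)\Big).$$
The mapping spaces are based at the constant maps, and the limit is taken along restriction. Restriction passes to the cokernels because every subgroup of order $p$ in $G_{m+1}$ lies in $G_m$.

Let $\sigma$ act on $M_r(V)$ as $(-1)^{n-1}$ times the cyclic permutation of the $n$ coordinates. Define $\Psi_r(V)$ to be the image of the invariants in the coinvariants:
$$\Psi_r(V)=\operatorname{im}\big(\ker(1-\sigma)\to M_r(V)\to\operatorname{coker}(1-\sigma)\big).$$
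Then $\Psi_r$ is a functor from the homotopy category of pointed spaces to abelian groups. Its definition uses no stable maps.

**Proposition 3.** *There are homomorphisms*
$$\iota_r:\pi_0Z\to\Psi_r(\Omega^\infty\Sigma^{2-p^r}Z),$$
*natural in $Z\in\mathcal T$. For each $Z$, the map $\iota_r$ is bijective for all sufficiently large $r$.*

*Proof.* We have $\pi_2\operatorname{Map}(BG,\Omega^\infty\Sigma^{2-n}Z)=\pi_nF(BG_+,Z)$. Lemmas 1 and 2, together with the splitting $\Sigma^\infty B\mathbb T_+\simeq\mathbb S\oplus\Sigma^\infty\mathbb{CP}^\infty$, give natural isomorphisms
$$M_r(\Omega^\infty\Sigma^{2-n}Z)\cong\pi_n\big(Z\otimes S^n\otimes (B\mathbb T_+)^{\otimes n}\big)\cong\bigoplus_{I\subseteq\mathbb Z/n}M_I,$$
where $M_I=\pi_0\big(Z\otimes(\mathbb{CP}^\infty)^{\otimes I}\big)$.

The cyclic permutation has degree $(-1)^{n-1}$ on $S^n$. Hence $\sigma$ is the identity on $M_\varnothing=\pi_0Z$, and it permutes the other summands by translating $I$. So $M_\varnothing$ is naturally a direct summand of $\Psi_r$. Let $\iota_r$ be its inclusion.

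Choose $c,e\ge1$ such that $\pi_iZ=0$ for $i<-2c$ and $p^e\cdot\mathrm{id}_Z=0$. Then $p^e$ kills every $M_I$, and $M_I=0$ for $|I|>c$. Suppose that $n\ge cp^e$.

If $0<|I|\le c$, the stabilizer of $I$ in $\mathbb Z/n$ acts freely on $I$, so it has order at most $c$. The length $\ell$ of the orbit of $I$ is thus a power of $p$ that is at least $p^e$.

Let $(x_I)$ be a $\sigma$-invariant element. Its components along such an orbit all have the same image in the coinvariants, so their sum has image $\ell[x_I]=0$. Only $x_\varnothing$ survives, and $\iota_r$ is surjective. ∎

### 2.3. Construction of $\Phi$

Let $X/p$ and $Y/p$ be finite. For $U\in\mathcal T$, the spectra $F(U,X)$ and $F(U,Y)$ lie in $\mathcal T$, by a thick subcategory argument. In particular, the functor $h_X=[-,X]$ on $\mathcal T$ takes values in finite groups. Also $h_X=h_{X_p}$.

**Lemma 4.** *The map $[X_p,Y_p]\to\operatorname{Nat}(h_X,h_Y)$ is bijective.*

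*Proof.* Put $X_{(s)}=\Sigma^{-1}X/p^s\in\mathcal T$. The colimit $X'$ of the $X_{(s)}$ is the fiber of $X\to X[1/p]$, so $h_X=\operatorname{colim}h_{X_{(s)}}$. By Yoneda's lemma and the vanishing of $\lim^1$ for finite groups,
$$\operatorname{Nat}(h_X,h_Y)=\lim_s[X_{(s)},Y]=[X',Y].$$
Since $X'$ is $p$-torsion and $X'\to X_p$ is a mod $p$ equivalence, $[X',Y]=[X',Y_p]=[X_p,Y_p]$. ∎

For each $U\in\mathcal T$, fix an identification $U=\Sigma^{-a}\Sigma^\infty K$ with $K$ a finite pointed complex. For $\ell\ge a$ we have
$$\Omega^\infty\Sigma^{-\ell}F(U,X)\simeq\operatorname{Map}_*(\Sigma^{\ell-a}K,\Omega^\infty X).$$
A pointed map $g:\Omega^\infty X\to\Omega^\infty Y$ therefore induces, by postcomposition, pointed maps
$$g_{U,\ell}:\Omega^\infty\Sigma^{-\ell}F(U,X)\to\Omega^\infty\Sigma^{-\ell}F(U,Y).$$
For all large $r$, Proposition 3 lets us define a homomorphism
$$g_r(U)=\iota_r^{-1}\circ\Psi_r(g_{U,p^r-2})\circ\iota_r:\ [U,X]\to[U,Y].$$

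For fixed objects and maps, each of the following identities holds for all large $r$.

- $(g'g)_r(U)=g'_r(U)\,g_r(U)$, because $\Psi_r$ is a functor.
- $(\Omega^\infty f)_r(U)=f_*$, because $\iota_r$ is natural.
- $u^*g_r(U)=g_r(U')u^*$ for $u:U'\to U$. Indeed, for large $\ell$ the map $\Sigma^\ell u$ is represented by a map of finite complexes. Precomposition with that map commutes with postcomposition by $g$. Now use the naturality of $\iota_r$.

Fix a nonprincipal ultrafilter on the positive integers. Since $\operatorname{Hom}([U,X],[U,Y])$ is finite, the sequence $g_r(U)$ has a limit $g_\infty(U)$ along this ultrafilter. The three identities pass to the limit.

By the third identity, $g_\infty$ is a natural transformation $h_X\to h_Y$. Let $\Phi(g):X_p\to Y_p$ correspond to it under Lemma 4. The first two identities give Theorem A. ∎

## 3. Proof of Theorem B(1)

We use a natural transformation that vanishes on the unit. This device for producing ghosts appears in [BCCM, MX, MSXZ]. Our transformation is a spectral Kodaira–Spencer class. The use of a generic parameter is in the spirit of the dimension bounds of Rouquier [Ro] and Oppermann [O].

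### 3.1. Reduction to a polynomial ring

A map $A\to B$ is *flat* if $\pi_0B$ is flat over $\pi_0A$ and $\pi_*B=\pi_0B\otimes_{\pi_0A}\pi_*A$. Flat base change tensors homotopy groups, and groups of maps between finite modules, with $\pi_0B$. So it preserves ghosts. If it is faithfully flat, it also preserves nonzero maps between finite modules.

Spherical Witt vectors $S_R$ exist for every perfect $\mathbb F_p$-algebra $R$. They are connective and $p$-complete, with $H\mathbb F_p\otimes S_R=HR$. Maps from $S_R$ to a connective $p$-complete $E_\infty$-ring $B$ correspond to ring maps $R\to\pi_0B/p$ [Lu, Example 5.2.7].

Suppose $k$ contains algebraically independent elements $t_1,\dots,t_d$, with $1\le d<\infty$. Let $\Lambda$ be the localization of $\mathbb S[t_1,\dots,t_d]=\Sigma^\infty_+\mathbb N^d$ at the prime ideal $(p)$ of $\mathbb Z[t_1,\dots,t_d]$.

By the universal property and a check on mod $p$ homology, the $p$-completion of $\Sigma^\infty_+\mathbb N[1/p]^d$ is $S_R$ for $R=\mathbb F_p[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}]$. We obtain an $E_\infty$-map $\Lambda\to S_k$. It is faithfully flat, since on $\pi_0$ it is a local map of discrete valuation rings with uniformizer $p$.

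It therefore suffices to find $d$ ghosts between finite $\Lambda$-modules with nonzero composite.

### 3.2. The derivative ghost

The multiplication map identifies $\mathbb S[t]$, as an $\mathbb S[x,y]$-module, with the cofiber of $x-y$. Let $B$ be an $E_\infty$-ring and $M$ a module over $B[t]=B\otimes\mathbb S[t]$. Tensoring with $M$ over $\mathbb S[y]$ gives a natural cofiber sequence
$$M[x]\xrightarrow{x-t}M[x]\xrightarrow{\mu}M\xrightarrow{\delta}\Sigma M[x].$$
It is $B[x]$-linear, with $x$ acting on $M$ as $t$. Define the $B[t]$-linear map
$$\kappa_M=\Sigma\mu\circ\delta:M\to\Sigma M.$$
Since $\kappa$ is given by tensoring with a fixed bimodule map, it commutes with base change in $B$ and with tensoring by $B$-modules.

**Lemma 5.** *The map $\kappa_M$ is a ghost. Moreover, let $\gamma(t)\in(\pi_mB)[t]$, and form the cofiber sequence*
$$\Sigma^mB[t]\xrightarrow{\gamma}B[t]\xrightarrow{j}C\xrightarrow{q}\Sigma^{m+1}B[t].$$
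*Then $\kappa_C=\Sigma(j\gamma')\circ q$, where $\gamma'=d\gamma/dt$.*

*Proof.* If $M$ is free, then $\mu$ has a section, so $\kappa_M=0$. By naturality, $\kappa_M$ is a ghost for every $M$.

The map $j:B[x]\to C[x]$ and the identity of $C$ extend to a map from the triangle of $\gamma$ to the triangle of $x-t$. Its remaining component $g\in(\pi_mC)[x]$ satisfies
$$\delta=\Sigma g\circ q,\qquad (x-t)g=j\gamma(x)=j\big(\gamma(x)-\gamma(t)\big).$$
Multiplication by the monic polynomial $x-t$ is injective. So $g$ is $j$ times the difference quotient of $\gamma$, and $\mu g=j\gamma'$. ∎

**The two-cell counterexample.** Choose $m>0$ and linearly independent elements $\alpha,\beta\in\pi_m\mathbb S$ of order $p$. For $p=2$, take $m=8$. For odd $p$, take the stem of $\alpha_1\beta_1^{p-1}$, which also contains an independent element of the image of $J$ [Ra, §4.4].

Let $C$ be the cofiber of $\gamma=\alpha+t_1\beta$ over $S_k$. By Lemma 5 and flat base change, the composite
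$$C\xrightarrow{q}\Sigma^{m+1}S_k\xrightarrow{\beta}\Sigma S_k\xrightarrow{j}\Sigma C$$
is a ghost.

The kernel of $q^*:\pi_mC\to[C,\Sigma C]$ is $\gamma\cdot\pi_0C=0$. Also $j\beta\neq0$, because $\beta\notin W(k)\cdot(\alpha+t_1\beta)$. So this ghost is nonzero.

### 3.3. Long composites

The variables $t_i$ give natural ghosts $\kappa_1,\dots,\kappa_d$ on $\Lambda$-modules. Write $\Theta_M:M\to\Sigma^dM$ for their composite. Smash powers of the two-cell example cannot give arbitrarily long composites, since $\beta$ is nilpotent. We detect $\Theta$ at height $h=d+2$ instead.

Let $E$ be Morava $E$-theory of height $h$. It is an even $E_\infty$-ring [GH], with
$$\pi_0E=W(\mathbb F_{p^h})[[u_0,\dots,u_d]],\qquad\mathfrak m=(p,u_0,\dots,u_d).$$
Put $\Gamma=L_{K(h)}(E\otimes E)$. Then $\pi_*\Gamma$ is the ring $C(\mathbb G,\pi_*E)$ of continuous functions on the profinite Morava stabilizer group. We may take the right unit to be the inclusion of the constants, and the multiplication $\Gamma\to E$ is evaluation at $1$ [H2]. Put $L=E\otimes\Lambda$.

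**Lemma 6.** *A finite $L$-module $M$ whose homotopy is $\mathfrak m$-power torsion is a retract of $E\otimes X$ for some finite $\Lambda$-module $X$.*

*Proof.* Choose a descending basis of open subgroups $\mathbb G_s\subset\mathbb G$. Let $\Gamma_s$ be the factor of $\Gamma$ cut out by the characteristic function of $\mathbb G_s$. For an $E$-module $N$, consider the natural maps
$$E\otimes N\to\Gamma\otimes_EN,\qquad\operatorname{colim}_s\Gamma_s\otimes_EN\to N.$$

Both are equivalences for $N=E/\mathfrak m$. For the first, $E\otimes E/\mathfrak m$ is already $K(h)$-local. For the second, $\operatorname{colim}_sC(\mathbb G_s,\pi_*E/\mathfrak m)=\pi_*E/\mathfrak m$. Hence both are equivalences on the localizing subcategory generated by $E/\mathfrak m$, which consists of the modules with $\mathfrak m$-power torsion homotopy.

For $N=M$, both maps are $L$-linear, with $E$ acting on the left factor. By compactness, $M$ is a retract of some $\Gamma_s\otimes_EM$. Hence it is a retract of $\Gamma\otimes_EM\simeq E\otimes M$.

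Write $M$ as a filtered colimit of finite $\Lambda$-modules $X_a$. By compactness again, $M$ is a retract of some $E\otimes X_a$. ∎

Put $y_i=u_i-t_iu_0$ for $1\le i\le d$, and define
$$C=L/y_1\otimes_L\cdots\otimes_LL/y_d,\qquad M=L/p\otimes_LL/u_0^{d+1}\otimes_LC.$$
The sequence $p,u_0^{d+1},y_1,\dots,y_d$ is regular. Indeed, filter $\pi_0L/(p,u_0^{d+1})$ by powers of $u_0$. On each filtration quotient, $y_i$ acts as $u_i$. So $M$ is even, with
$$\pi_0M=\mathbb F_{p^h}(t_1,\dots,t_d)[u_0]/(u_0^{d+1}).$$
In particular, Lemma 6 applies to $M$.

**Lemma 7.** *$\Theta_M\ne0$.*

*Proof.* Before localization, $M$ is the tensor product over $E$ of $E/p$, $E/u_0^{d+1}$ and the modules $E[t_i]/y_i$. The map $\kappa_i$ acts only on the factor $E[t_i]/y_i$. Lemma 5 computes it there, with $\partial y_i/\partial t_i=-u_0$.

The restriction of $\Theta_M$ along $C\to M$ is therefore, up to sign,
$$C\xrightarrow{q}\Sigma^dL\xrightarrow{u_0^d}\Sigma^dM,$$
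where $q$ is the projection to the top cell. Since $u_0^d\ne0$ in $\pi_0M$, it remains to show that $q^*:\pi_0M\to[C,\Sigma^dM]$ is injective.

Since $\pi_1(L/y_i)=0$, a self-map of $L/y_i$ is determined by its value on $1$. So $y_i$ is null on $L/y_i$. It is then null on $M$, and on $F_L(N,M)$ for every $L$-module $N$.

If $y_i$ acts as zero on $\pi_*Z$, the top-cell projection induces an injection $\pi_*Z\to\pi_{*-1}F_L(L/y_i,Z)$. The map $q^*$ is a composite of $d$ such injections. ∎

By Lemma 6, $M$ is a retract of $E\otimes X$ with $X$ finite over $\Lambda$. By naturality and Lemma 7, $E\otimes\Theta_X=\Theta_{E\otimes X}\neq0$. Hence $\Theta_X\ne0$, and $\operatorname{gh}(S_k)\ge d+1$. If $k$ has infinite transcendence degree, this holds for every finite $d$.

### 3.4. Inequivalent modules with the same homotopy

We use double ghosts, as in [MSXZ]. For $d\ge2$, let $g=g_2g_1:X\to Y$ be a nonzero composite of two ghosts between finite $S_k$-modules. Let $Z$ be its cofiber. The extension
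$$0\to\pi_*Y\to\pi_*Z\to\pi_*\Sigma X\to0$$
is the pushout of the extension for $g_1$ along $\pi_*g_2=0$. So $\pi_*Z\cong\pi_*(Y\oplus\Sigma X)$ as modules.

Suppose $Z\simeq Y\oplus\Sigma X$, and put $U=\Sigma^{-1}X/p^s$. The exact sequence $[U,Y]\to[U,Z]\to[U,\Sigma X]$ consists of $W(k)$-modules of finite length, and the middle length is the sum of the other two. So the first map is injective.

It follows that $g$ vanishes on $U$, which means that $g$ is divisible by $p^s$. This holds for all $s$, and $[X,Y]$ is finitely generated over $W(k)$. Hence $g=0$, a contradiction. This completes the proof of Theorem B(1). ∎

## 4. The upper bound

Let $A$ be admissible. Put $R=\pi_*A$, $W=W(k)$ and $A_k=A\otimes_{\mathbb S_p}S_k$. Then $R_k:=\pi_*A_k=R\otimes_{\mathbb Z_p}W$. Theorem B(2) is the case $A=\mathbb S_p$ of the next result.

**Proposition 8.** *Suppose $\operatorname{gh}(A)=1$. Then $R$ is self-injective. If $k$ has finite transcendence degree $d$, then $\operatorname{gh}(A_k)\le d+1$.*

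*Proof.* For an $A_k$-module $Y$, let $I_kY$ represent the functor
$$N\mapsto\operatorname{Hom}_W\big(\pi_0(N\otimes_{A_k}Y),\,W[1/p]/W\big).$$
Write $I$ for $I_{\mathbb F_p}$.

*Step 1: $\pi_*IZ$ is flat over $R$ for every finite $A$-module $Z$.* This follows Hovey's analysis of GH [H3].

A map $U\to IZ$ with $U$ finite is a continuous character of the compact group $[DU,Z]$. By GH, evaluation embeds this group in $\prod_x\pi_{|x|}Z$, where $x$ runs over the homogeneous elements of $\pi_*DU$. By Pontryagin duality, the character extends to the product and factors through finitely many coordinates. This says that $U\to IZ$ factors through a finite free $A$-module.

Take $U$ to be the cofiber of a map of finite free modules. It follows that every map from a finitely presented $R$-module to $\pi_*IZ$ factors through a finite free module. So $\pi_*IZ$ is flat, by Lazard's criterion.

The ring $R$ is the graded Matlis dual of the flat module $\pi_*IA$. Hence it is self-injective.

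*Step 2: for a finite $A_k$-module $Y$, the module $P=\pi_*I_kY$ has flat dimension at most $d$ over $R_k$.*

Since each $R_n$ is finitely generated, $I_kA_k\simeq A_k\otimes_AIA$. Thus $I_kY\simeq DY\otimes_AIA$. As an $A$-module, this is a filtered colimit of modules $U\otimes_AIA\simeq I(DU)$ with $U$ finite. So $P$ is flat over $R$ by Step 1. It is also $p$-power torsion.

Put $W^e=W\otimes_{\mathbb Z_p}W$. For any $R_k$-module $N$, we claim that
$$\operatorname{Tor}^{R_k}_i(P,N)\cong\operatorname{Tor}_i^{W^e}(W,P\otimes_RN).$$
To see this, apply $P\otimes_R-$ to a free $R_k$-resolution of $N$. The result is a resolution by sums of shifts of $W^e\otimes_WP$. These modules are acyclic for $W\otimes_{W^e}-$, and applying that functor gives the complex that computes the left side.

By dévissage, it suffices to show that $\operatorname{Tor}^{W^e}_i(W,V)=0$ when $i>d$ and $pV=0$. As $W$ and $W^e$ are $p$-torsion free, this group is $\operatorname{Tor}_i^{k\otimes_{\mathbb F_p} k}(k,V)$.

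The ring $k\otimes_{\mathbb F_p}k$ is the filtered colimit of the rings $k'\otimes_{\mathbb F_p}k'$ over finitely generated subfields $k'\subset k$. Each of these is a localization of a smooth $k'$-algebra of dimension at most $d$. So it has global dimension at most $d$, and the vanishing follows.

*Step 3: if $\pi_*J$ has flat dimension at most $d$ over $R_k$, and $f$ is a composite of $d+1$ ghosts, then $f\otimes_{A_k}J$ is a ghost.*

For $d=0$, this follows from the Künneth isomorphism. For $d>0$, choose a cofiber sequence $J'\to J_0\to J$ with $J_0$ free and $\pi_*J_0\to\pi_*J$ surjective. By induction, the first $d$ ghosts kill the boundary of any class with coefficients in $J$. The resulting class then lifts to coefficients in $J_0$, where the last ghost kills it.

*Conclusion.* Let $f:X\to Y$ be a composite of $d+1$ ghosts between finite $A_k$-modules. By Steps 2 and 3, $\pi_0(f\otimes_{A_k} I_kY)=0$. This map is the Matlis dual of $f^*:[Y,Y]\to[X,Y]$. So $f=f^*(\mathrm{id})=0$. ∎

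## 5. Proof of Theorem C

We adjoin witnesses in higher and higher degrees, as Shepperson and Strickland do for graded $\mathbb F_2$-algebras [SS].

Over an admissible ring $B$, the thick subcategory generated by $B/p$ has finite morphism sets. It therefore has countably many isomorphism classes. Call its objects *torsion*.

We build admissible augmented $A_0$-algebras $A_0\to A_1\to\cdots$. At stage $j$ we treat one pair $(i,X)$, where $i\le j$ and $X$ is a torsion $A_i$-module. We form the trivial square-zero extension
$$A_{j+1}=A_j\oplus\Sigma^{n_j}D(A_j\otimes_{A_i}X),$$
with $n_j$ so large that the new summand is $(N+j)$-connective. By countability, we can arrange that every pair that ever arises is treated at infinitely many stages.

Let $A=\operatorname{colim}A_j$. The new summands have finite homotopy groups and increasing connectivity. So $A$ is admissible and has the required homotopy groups.

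Let $f$ be a nonzero map of finite $A$-modules. By compactness it descends to a map $f_i:X\to Y$ of finite $A_i$-modules. For some $s$, the map $f$ is not divisible by $p^s$. It therefore stays nonzero after we precompose with $\Sigma^{-1}X/p^s\to X$. To show that $f$ is not a ghost, we may thus assume that $X$ is torsion.

Choose a stage $j$ at which $(i,X)$ is treated, and let $f_j:X_j\to Y_j$ be the base change to $A_j$. The map $\pi_0(f_j\otimes_{A_j}DX_j)$ is nonzero, since it sends $\mathrm{id}_{X_j}$ to $f_j\neq0$. As an $A_j$-module, $\Sigma^{n_j}DX_j$ is a retract of $A$. Hence $f=f_j\otimes_{A_j}A$ is not a ghost.

So $A$ satisfies GH, and $\pi_*A$ is self-injective by Proposition 8.

Now let $A_0=\mathbb S_p$. Proposition 8 gives the upper bound for $\operatorname{gh}(A_k)$. For the lower bound, take the finite $\Lambda$-module $X$ of §3.3. The maps $\kappa_i$ on $A\otimes X$ are ghosts by Lemma 5. They remain ghosts after the flat base change $A\otimes\Lambda\to A_k$. Their composite is nonzero, because it is nonzero after further base change along the augmentation $A_k\to S_k$. ∎

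Shepperson and Strickland proved the following statement with $\mathbb F_2$ in place of $\mathbb Z_p$, and conjectured this version [SS, §1].

**Corollary 9.** *Let $R$ be a nonnegatively graded, graded-commutative ring with $R_0=\mathbb Z_p$ and with $R_n$ finite for $n>0$. For every $N\geq1$, the ring $R$ embeds in a self-injective ring with the same properties, by a map that is bijective in degrees below $N$.*

*Proof.* Regard $R$ as a commutative differential graded $\mathbb Z_p$-algebra with zero differential. It defines an admissible $E_\infty$-ring $A_0$ with $\pi_*A_0=R$. Apply Theorem C. ∎
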